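\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\rD}{{\rm D}}
\newcommand{\re}{{\rm e}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1} --- #2\\}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Robust chaos in the competitive Lotka--Volterra equations:\\ Lorenz attractors with four species.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lotka--Volterra equations for three or fewer competing species cannot be chaotic. For four species chaos has been seen in simulations since the early 1980s, but the evidence has remained numerical. We prove that for every $n \ge 4$ an open set of $n$-species competition systems has a Lorenz attractor on which all species coexist. Every orbit in its basin has a positive Lyapunov exponent, and almost every orbit is distributed according to one invariant measure of positive entropy. The proof passes through a piecewise-linear limit of the equations and does not use a computer.
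\end{abstract}

\section{Introduction}
\label{sec:intro}

Populations can fluctuate irregularly in a constant environment. This has been recorded in microbial food webs \cite{Be05} and in a plankton community kept in isolation for several years \cite{Be08}, and models suggest that competition alone can be the cause \cite{HuWe99}. Growth rates and interaction strengths are never known exactly, so it matters whether a chaotic attractor survives all small changes to them. When it does the chaos is called robust \cite{BaYo98}.

The standard model of competition is the Lotka--Volterra system, in which per capita growth rates decrease linearly with the densities \cite{HoSi98}. Hirsch \cite{Hi88} showed that the long-term dynamics of $n$ competitors take place on a simplex of dimension $n-1$, and this rules out chaos for $n \le 3$. Smale \cite{Sm76} showed that the dynamics on the simplex are essentially arbitrary if nonlinear growth rates are allowed. Within the Lotka--Volterra class, Kozlov and Vakulenko \cite{KoVa13} realised prescribed structurally stable dynamics by taking sufficiently many species.

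Neither approach applies to the first possible case, four Lotka--Volterra competitors, where only twenty coefficients are available. Here strange attractors were found numerically by Arneodo {\em et al.}~\cite{ArCo82}, and later explored by Vano {\em et al.}~\cite{Va06} and by Roques and Chekroun \cite{RoCh11}. Wang and Xiao \cite{WaXi10} attributed chaos in a four-species system to a Shilnikov homoclinic orbit. As Susits and T\'oth \cite{SuTo24} point out, the existence of this orbit rests on simulation. Moreover such an orbit yields horseshoes, which do not attract, and is compatible with stable periodic orbits at a dense set of nearby parameter values. We know of no proof that four Lotka--Volterra competitors can have a chaotic attractor, even at one parameter point.

In this paper we show that they have one throughout an open set of parameter values, and that the same is true of any larger number of competitors. Thus four is exactly the number of species needed both for chaos and for robust chaos. The attractor is singular-hyperbolic, like the geometric Lorenz attractors of \cite{AfBy77,GuWi79}, so its basin contains no stable periodic orbits.

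Our method is to scale the coefficients so that the equations approach a piecewise-linear relay system. In the relay system we construct a homoclinic butterfly to a neutral saddle. Shilnikov \cite{Sh81} identified this configuration as a source of Lorenz attractors in smooth systems; see \cite{Ro00,MoPa05} for the non-symmetric case and \cite{OvTu17} for an application. Lorenz attractors of a different piecewise-linear system were obtained in \cite{BeBa19}. We then carry a trapping region and an expanding cone from the piecewise-linear limit to the nonlinear equations, a technique used for border-collision bifurcations of maps in \cite{SiGl21}. The main difficulty is the butterfly itself. The simplest homoclinic loops return to opposite sides of the saddle, so one separatrix has to be steered to the other side through a long sequence of switchings.

We begin in section~\ref{sec:model} by relating the competition equations to the relay system. The main result is stated in section~\ref{sec:main}. In section~\ref{sec:relay} we describe the orbits of the relay system and construct the butterfly, and in section~\ref{sec:proof} we prove the main result. Section~\ref{sec:conc} discusses what remains open. Two calculations are deferred to appendices.

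\section{The competition equations and a relay system}
\label{sec:model}

The competitive Lotka--Volterra equations are
\begin{equation}
\dot{x}_i = x_i \Big( r_i - \sum_{j=1}^n a_{ij} x_j \Big), \qquad i = 1,\ldots,n,
\label{eq:LV}
\end{equation}
where $x_i \ge 0$ is the density of species $i$, and all $r_i$ and $a_{ij}$ are strictly positive.

We compare \eqref{eq:LV} to a system with variable $Z = (Y,Q,W) \in \R^3$ and parameters $\tau_\pm$, $\beta_\pm$, $\sigma$, and $k > 0$. For $\ee > 0$ let
\[
\Theta_\ee(W) = \ee \ln \big( 1 + \re^{W/\ee} \big), \qquad H_\ee(W) = -k + (1+k) \Theta_\ee'(W),
\]
and let $f_\ee$ be the vector field
\begin{equation}
\dot{Y} = q + \sigma y, \qquad \dot{Q} = y + \sigma q, \qquad \dot{W} = y - H_\ee(W),
\label{eq:relay}
\end{equation}
where
\[
y = Y + \tau_- W + (\tau_+ - \tau_-) \Theta_\ee(W), \qquad
q = Q - \beta_- W - (\beta_+ - \beta_-) \Theta_\ee(W).
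\]
For $\ee = 0$ we put $\Theta_0(W) = \max(W,0)$, and let $H_0(W)$ be $1$ for $W > 0$, be $-k$ for $W < 0$, and be the interval $[-k,1]$ for $W = 0$. Then \eqref{eq:relay} is a piecewise-linear Filippov system \cite{Fi88} that we call the {\em relay system}.

The next result realises $f_\ee$, up to a small error, inside \eqref{eq:LV}. Two species stay close to constant densities and supply $y$ and $q$. The other two displace one another rapidly and supply the switch. As in \cite{Sm76}, a strong term regulating the total density makes the system competitive.

\begin{lemma}
Let $n \ge 4$, $\tau_+ \ne \tau_-$, $\beta_+ \ne \beta_-$, and $\ee, \eta > 0$, and let $K \subset \R^3$ be a closed ball. There is a non-empty open set of positive coefficients $(r_i,a_{ij})$ for which \eqref{eq:LV} has the following properties.
\begin{enumerate}
\item
The open orthant contains a locally invariant three-dimensional $C^3$ manifold $\mathcal{M}$ with coordinates $Z \in K$. On $\mathcal{M}$ the system is $\dot{Z} = f(Z)$, where $f$ is $C^3$ and $\| f - f_\ee \|_{C^1(K)} < \eta$.
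\item
There is a $C^1$ submersion $\pi$ that retracts a neighbourhood of $\mathcal{M}$ onto $\mathcal{M}$. While the orbit of $\pi(x)$ remains in $K$, the map $\pi$ commutes with the flow and the orbits of $x$ and $\pi(x)$ approach one another at a uniform exponential rate.
\end{enumerate}
\label{le:realise}
\end{lemma}

\begin{proof}
For $\alpha > 0$ define the affine functions
\[
\hat{y} = \frac{(\tau_- - \tau_+)(x_1 - 1)}{\alpha}, \qquad
\hat{q} = \frac{(\beta_+ - \beta_-)(x_2 - 1)}{\alpha}, \qquad
\hat{w} = \hat{y} + k - (1+k) x_3,
\]
\[
G_1 = \frac{\alpha (\hat{q} + \sigma \hat{y} + \tau_- \hat{w})}{\tau_- - \tau_+}, \qquad
G_2 = \frac{\alpha (\hat{y} + \sigma \hat{q} - \beta_- \hat{w})}{\beta_+ - \beta_-}, \qquad
G_3 = \frac{\hat{w}}{\ee}, \qquad G_4 = 0.
\]
Let $d = (\alpha \ee, \alpha \ee, 1, 1)$ and $z_0 = 3 - x_1 - x_2 - x_3 - x_4$. Consider
\begin{equation}
\begin{aligned}
\dot{x}_i &= x_i \big( \delta^{-1} d_i z_0 + G_i + \delta \tilde{G}_i \big), && i \le 4, \\
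\dot{x}_i &= x_i \big( \delta^{-1} (1 - x_i) + \delta \tilde{G}_i \big), && i \ge 5,
\end{aligned}
\label{eq:family}
\end{equation}
where $\tilde{G}_i = \tilde{r}_i - \sum_j \tilde{a}_{ij} x_j$ and all $\tilde{r}_i, \tilde{a}_{ij}$ range over $(0,1)$. For fixed $\alpha$ and small $\delta > 0$ these are systems \eqref{eq:LV} whose coefficients are positive and fill an open cube.

Let $z_i = \alpha^{-1} \ln x_i - \ee \ln x_4$ for $i = 1,2$, and
\[
W = \ee \ln (x_3/x_4), \qquad Y = (\tau_- - \tau_+) z_1 - \tau_- W, \qquad Q = (\beta_+ - \beta_-) z_2 + \beta_- W.
\]
Then $Z$ is a linear function of $(\ln x_1,\ldots,\ln x_4)$ whose kernel is spanned by $d$. Along any line in this direction $x_1 + \cdots + x_4$ increases from $0$ to $\infty$. So $(Z,z_0,x_5,\ldots,x_n)$ are coordinates on the open orthant. The terms of order $\delta^{-1}$ cancel from $\dot{Z}$, leaving
\[
\dot{Z} = (\hat{q} + \sigma \hat{y},\, \hat{y} + \sigma \hat{q},\, \hat{w}) + O(\delta), \qquad
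\delta \dot{z}_0 = -z_0 \sum_{i \le 4} d_i x_i + O(\delta).
\]
Thus \eqref{eq:family} is a slow-fast system with the normally attracting critical manifold $z_0 = 0$, $x_5 = \cdots = x_n = 1$.

On this manifold $x_4$ is determined by
\[
x_4 \big( 1 + \re^{W/\ee} \big) = 3 - \re^{\alpha (z_1 + \ee \ln x_4)} - \re^{\alpha (z_2 + \ee \ln x_4)}.
\]
By the implicit function theorem $x_4$ extends smoothly to $\alpha = 0$, where $\ee \ln x_4 = -\Theta_\ee(W)$. Hence, as $\alpha \to 0$, we have $x_3 \to \Theta_\ee'(W)$ and $(x_i - 1)/\alpha \to z_i - \Theta_\ee(W)$ for $i = 1,2$, in $C^1$ on compact sets. It follows that $\hat{y} \to y$, $\hat{q} \to q$, and $\hat{w} \to y - H_\ee(W)$. Fix $\alpha$ so that the reduced vector field is within $\eta/2$ of $f_\ee$ in $C^1(K)$.

Fenichel's theorem \cite{Fe79,Jo95} states that a compact, normally attracting piece of a critical manifold persists for small $\delta$, together with an invariant, exponentially contracting fibration of a neighbourhood. Both are smooth to any prescribed finite order, jointly in the variables and $\delta$. We apply this over a ball larger than $K$, treating $\tilde{r}_i, \tilde{a}_{ij} \in [0,1]$ as constant slow variables. This gives (i) and (ii) for all sufficiently small $\delta$.
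\end{proof}

\section{Robust chaotic coexistence}
\label{sec:main}

We first say which attractors we have in mind. Throughout, $\varphi_t$ denotes the flow of the system under discussion.

\begin{definition}
A compact invariant set $\Lambda$ is {\em attracting} if it has a forward invariant open neighbourhood $U$ with $\Lambda = \bigcap_{t \ge 0} \varphi_t(U)$. It is an {\em attractor} if it is also the $\omega$-limit set of one of its points. Its {\em basin} is the set of points whose forward orbits converge to $\Lambda$.
\end{definition}

\begin{definition}
A compact invariant set $\Lambda$ of a three-dimensional flow is {\em singular-hyperbolic} if its equilibria are hyperbolic and there is a continuous invariant splitting $E^s \oplus E^{cu}$ over $\Lambda$, with $\dim E^s = 1$, such that for some $C, \gamma > 0$ and all $t \ge 0$,
\begin{gather}
\big\| \rD \varphi_t|_{E^s} \big\| \, \big\| (\rD \varphi_t|_{E^{cu}})^{-1} \big\| \le C \re^{-\gamma t}, \label{eq:dom} \\
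\big\| \rD \varphi_t|_{E^s} \big\| \le C \re^{-\gamma t}, \qquad
\big| \det (\rD \varphi_t|_{E^{cu}}) \big| \ge C^{-1} \re^{\gamma t}. \label{eq:sh}
\end{gather}
By a {\em Lorenz attractor} we mean a singular-hyperbolic attractor that contains exactly one equilibrium and is not a single point.
\end{definition}

We can now state the main result.

\begin{theorem}
For every $n \ge 4$ there is a non-empty open set of positive coefficients $(r_i,a_{ij}) \in \R^{n + n^2}$ for which \eqref{eq:LV} has an attractor $\Lambda \subset (0,\infty)^n$ with the following properties.
\begin{enumerate}
\item
$\Lambda$ is a Lorenz attractor of the flow on a three-dimensional, exponentially attracting, locally invariant manifold.
\item
Every point $x$ in the basin of $\Lambda$ satisfies
\begin{equation}
\liminf_{t \to \infty} \frac{1}{t} \ln \| \rD \varphi_t(x) \| > 0.
\label{eq:lyap}
\end{equation}
\item
There is an ergodic invariant probability measure $\mu$ with support $\Lambda$ and positive entropy such that, for Lebesgue almost every $x$ in the basin and every continuous $\phi : \R^n \to \R$,
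\[
\lim_{t \to \infty} \frac{1}{t} \int_0^t \phi(\varphi_{t'}(x)) \,dt' = \int \phi \,d\mu.
\]
\end{enumerate}
\label{th:main}
\end{theorem}

Since $\Lambda$ is compact, every density is bounded away from zero along any forward orbit in the basin. The bound $n \ge 4$ is sharp. For $n \le 3$ every non-zero recurrent orbit lies in a simplex of dimension at most two \cite{Hi88}. It is therefore an equilibrium or a periodic orbit, and all invariant probability measures have zero entropy.

Besides Fenichel's theorem the proof uses two published results. Let $\varsigma_1 \ge \varsigma_2 \ge \varsigma_3$ denote the singular values of $\rD \varphi_t$ for a three-dimensional flow.

\begin{theorem}[{\cite[Theorem A and the remark following it]{BoGo09}}]
Suppose $\varsigma_3/\varsigma_2$ decays exponentially as $t \to \infty$, uniformly on a compact invariant set. Then this set has a continuous invariant splitting $E^s \oplus E^{cu}$, with $\dim E^s = 1$, that satisfies \eqref{eq:dom}.
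\label{th:BG}
\end{theorem}

\begin{theorem}[{\cite[Theorems B and C, Corollary 2]{ArPa09}}]
A singular-hyperbolic attractor of a $C^2$ flow on a closed three-manifold is the support of an ergodic invariant probability measure that gives the time averages of Lebesgue almost every point of the basin. This measure has a positive Lyapunov exponent, and its entropy equals that exponent.
\label{th:APPV}
\end{theorem}

\section{A homoclinic butterfly in the relay system}
\label{sec:relay}

In this section we describe the orbits of \eqref{eq:relay} with $\ee = 0$. Forward orbits are unique, see Appendix \ref{app:smooth}. We write points of the switching plane $W = 0$ as $(Y,Q)$.

Orbits cross this plane upwards where $Y > 1$ and downwards where $Y < -k$. In the strip $-k < Y < 1$ they slide along it. In the coordinates $u = \frac{1}{2}(Q + Y)$ and $s = \frac{1}{2}(Q - Y)$ the sliding motion is
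\begin{equation}
\dot{u} = (1 + \sigma) u, \qquad \dot{s} = -(1 - \sigma) s.
\label{eq:slide}
\end{equation}
When $\sigma = 0$ the origin is a neutral saddle and sliding conserves $I = u s = \frac{1}{4}(Q^2 - Y^2)$. The unstable separatrices then leave the strip at $(1,1)$ and $(-k,-k)$.

\begin{definition}
A {\em positive} or {\em negative excursion} is an orbit segment that has its ends on $W = 0$ and otherwise lies in $W > 0$ or $W < 0$, respectively. An orbit segment is {\em regular} if it starts and ends in the open strip, consists of finitely many excursions and sliding segments (with interiors in the open strip), and has $Y \notin [-k,1]$ wherever two excursions meet.
\end{definition}

With $\sigma = 0$, positive excursions obey
\begin{equation}
\dot{Y} = Q - \beta W, \qquad \dot{Q} = Y + \tau W, \qquad \dot{W} = Y + \tau W - h,
\label{eq:half}
\end{equation}
where $(\tau,\beta,h) = (\tau_+,\beta_+,1)$. After the substitution $Z \mapsto -Z$, negative excursions obey \eqref{eq:half} with $(\tau,\beta,h) = (\tau_-,\beta_-,k)$. We replace $(\tau,\beta)$ by new parameters $(\lambda,\kappa)$, with $\kappa > 0$ and $\lambda$ large, through
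\begin{equation}
\tau = 2 \lambda, \qquad \beta = 1 + \lambda^2 + \frac{\pi^2}{T^2}, \qquad T = \frac{\ln(\kappa \lambda) - 1}{\lambda}.
\label{eq:gain}
\end{equation}
The next result, proved in Appendix \ref{app:exc}, shows that excursions are then brief and act like impacts.

\begin{lemma}
The following hold for \eqref{eq:half}--\eqref{eq:gain} when $\lambda$ is sufficiently large.
\begin{enumerate}
\item
If $h - Y > \max(0,\kappa Q)$, then $(Y,Q)$ is the end of a positive excursion. Its starting point is $(h,\, Q - h T) + O(1/\lambda)$ and has first component greater than $h$.
\item
If $v > 0$, then $(h,v)$ is the start of a positive excursion. Its end point is $(h - \kappa v,\, v) + o(1)$.
\end{enumerate}
These statements are uniform for $h > 0$, $\kappa > 0$, and $(Y,Q)$ or $v$, in compact subsets of the stated ranges. The error bounds also hold for first derivatives with respect to these variables.
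\label{le:exc}
\end{lemma}

We use parameters $(\lambda_\pm,\kappa_\pm)$ on the two sides of the plane. Let $F_\pm$ send the end of a positive or negative excursion of type (i) to its start. Let $E_+(v)$ and $E_-(v)$ be the ends of the excursions of type (ii) from $(1,v)$ and $(-k,-v)$. Each $F_\pm$ is a transition map between transversal crossings of the plane in opposite directions, so it is an orientation-reversing local diffeomorphism. As $\lambda_- \to \infty$,
\begin{equation}
F_-(Y,Q) \to (-k,Q), \qquad E_-(v) \to (-k + \kappa_- v, -v),
\label{eq:minusLimit}
\end{equation}
in $C^1$, the first limit holding where $Y + k > \max(0,-\kappa_- Q)$.

We now show that both separatrices can return to the saddle along the half-line $u = 0$, $s > 0$.

\begin{proposition}
There exist $b \in (0,\frac{1}{4})$, $A \in (0,\frac{3}{2})$, and parameter values with $\sigma = 0$, $\tau_+ \ne \tau_-$, and $\beta_+ \ne \beta_-$, such that the following hold.
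\begin{enumerate}
\item
The orbits of $(u,s) = (\pm b,0)$ first return to the square $\{ |u|, |s| \le b,\, W = 0 \}$ at $(u,s) = (0,b)$. For small $|s|$ and all nearby parameter values, including $\sigma \ne 0$, the orbit of $(\pm b,s)$ is regular up to its first return $(g_\pm(s),b)$, and $g_\pm$ is smooth in $s$ and the parameters.
\item
$g_\pm'(0) = \mp A$.
\item
The derivative of $(g_+(0),g_-(0))$ with respect to $(\kappa_+,\kappa_-,k)$ has rank two.
\end{enumerate}
\label{pr:butterfly}
\end{proposition}

\begin{proof}
We keep $k \in [\frac{3}{2},\frac{5}{2}]$. We first take $\lambda_+$ large and then take $\lambda_-$ much larger. In this proof $o(1)$ refers to $\lambda_+ \to \infty$.

{\em The right separatrix.}
The $u$-component of $E_+(1)$ is $1 - \kappa_+/2 + o(1)$. It therefore has a simple zero at some $\kappa_+ = 2 + o(1)$, which we fix. The separatrix then lands at $(Y,Q) = (-1,1) + o(1)$, inside the strip, and slides to the origin. The excursion from $(1,v)$ changes $I$ from $I_0 = \frac{1}{4}(v^2 - 1)$ to $I_1 = \frac{1}{4}(v^2 - (1 - \kappa_+ v)^2) + o(1)$. So at $v = 1$ we have $d I_1/d I_0 = -A$, where $A = 1 + o(1)$.

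{\em A limiting backward orbit.}
Let $T$ be given by \eqref{eq:gain} for $(\lambda_+,\kappa_+)$, and let $N = \lfloor 2/T \rfloor$. Note that $1/\lambda_+ = o(T)$ and $N/\lambda_+ = o(1)$. For $P = (Y,Q)$ with $|Y|, |Q| \le \frac{1}{4}$ define
\[
(Y_1,Q_1) = F_+(P), \qquad (Y_{j+1},Q_{j+1}) = F_+(-k,Q_j), \quad j = 1,\ldots,N-1.
\]
Lemma \ref{le:exc}(i) applies throughout $[-3,\frac{1}{4}]^2$. Each step changes $Q_j$ by $-T + O(1/\lambda_+)$, so all arguments of $F_+$ remain in this square. Also $\partial Q_{j+1}/\partial Q_j = 1 + O(1/\lambda_+)$, and at fixed $Q_j$ we have $\partial Q_{j+1}/\partial k = O(1/\lambda_+)$. Therefore
\begin{equation}
Y_N = 1 + O(1/\lambda_+), \qquad Q_N = Q - 2 + o(1),
\label{eq:YNQN}
\end{equation}
in $C^1$ with respect to $(P,k)$. Consider the equations
\begin{equation}
Y_N = -k + \kappa_- k, \qquad Q_N = -k.
\label{eq:match0}
\end{equation}
By \eqref{eq:YNQN}, at $P = 0$ they have a solution $k = 2 + o(1)$, $\kappa_- = \frac{3}{2} + o(1)$ at which their Jacobian with respect to $(k,\kappa_-)$ is invertible. At this solution, for $1 \le j < N$,
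\begin{equation}
-\kappa_- Q_j \le \kappa_- \big( k - \tfrac{1}{2} T \big) = Y_N + k - \tfrac{1}{2} \kappa_- T < 1 + k < Y_j + k.
\label{eq:margin}
\end{equation}
We now fix $\lambda_+$, and with it $N$.

{\em The left separatrix.}
Let $\Psi = (F_+ \circ F_-)^{N-1} \circ F_+$. By \eqref{eq:minusLimit} and \eqref{eq:margin}, there is a fixed neighbourhood of the above point $(P,k,\kappa_-)$ on which $\Psi$ is defined for large $\lambda_-$. On it $\Psi$ converges in $C^1$ to $\Psi_\infty = (Y_N,Q_N)$ as $\lambda_- \to \infty$. Suppose
\begin{equation}
\Psi(P) = E_-(k).
\label{eq:match}
\end{equation}
Then the left separatrix makes $2N$ excursions, alternately negative and positive, and lands at $P$. By Lemma \ref{le:exc}(i), consecutive excursions meet where $Y \notin [-k,1]$.

Equation \eqref{eq:match} converges in $C^1$ to \eqref{eq:match0}. Hence there is a small $s_0 > 0$, independent of $\lambda_-$, with the following property. For large $\lambda_-$ and each $P$ with $u = 0$ and $0 \le s \le s_0$, equation \eqref{eq:match} has a non-degenerate solution $(k,\kappa_-)$. This solution depends continuously on $s$ and is close to the one found above.

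{\em The derivative along the left separatrix.}
For such a solution let $V = (V_Y,V_Q)$ be the derivative of the landing point $\Psi^{-1}(E_-(v))$ at $v = k$. Thus $\rD \Psi \, V = E_-'(k)$, and the right-hand side approaches $(\kappa_-,-1)$.

The map $\Psi_\infty$ depends on $P$ only through $Q_1$, so $\rD \Psi_\infty$ has rank one. Its kernel is spanned by a vector $(1,o(1))$ and its image by $\rD \Psi_\infty e_2 = (0,1) + o(1)$, where $e_2 = (0,1)$. This image does not contain $(\kappa_-,-1)$. It follows that, as $\lambda_- \to \infty$ and uniformly in $s$, we have $\| V \| \to \infty$ and the direction of $V$ approaches the kernel. Moreover
\[
\det(\rD \Psi) \, V_Y = \det \big[ E_-'(k),\, \rD \Psi \, e_2 \big] > 0.
\]
Here $\det(\rD \Psi) < 0$ because $\Psi$ is a composition of $2N - 1$ orientation-reversing maps. So $V_Y < 0$, and $V_Y + V_Q \to -\infty$.

The passage from $(-k,-v)$ to the landing point changes $I$ from $I_0 = \frac{1}{4}(v^2 - k^2)$ to some value $I_1$. At $v = k$ we have $d I_1/d I_0 = s (V_Y + V_Q)/k$. This quantity is continuous in $s$ and is zero at $s = 0$. Fix $\lambda_-$ so large that it is less than $-A$ at $s = s_0$, and that $\tau_- > \tau_+$ and $\beta_- > \beta_+$. Then fix $s \in (0,s_0)$ at which it equals $-A$. Finally take $b < \frac{1}{4}$ smaller than the $s$-components of both landing points.

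{\em Conclusion.}
Both orbits are regular and meet the square only at their ends. All of their transitions are transversal, except that each first excursion starts with $W = \dot{W} = 0$ and $\ddot{W} \ne 0$. For that excursion $W(t)/t^2$ is smooth in $t$, $v$, and the parameters, is non-zero at $t = 0$, and has a simple first zero. So the sequence of segments persists and varies smoothly, which proves (i).

When $\sigma = 0$ we have $I_0 = \pm b s$ and $I_1 = b g_\pm(s)$, which proves (ii). The value $g_+(0)$ is independent of $(k,\kappa_-)$ and has non-zero derivative with respect to $\kappa_+$. By the non-degeneracy of \eqref{eq:match} the left landing point is a local diffeomorphism as a function of $(k,\kappa_-)$. This proves (iii).
\end{proof}

Regular orbits survive smoothing together with their derivatives. The following result is proved in Appendix \ref{app:smooth}. We write $\varphi^\ee_t$ for the flow of $f_\ee$.

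\begin{lemma}
Let $Z(t)$, for $0 \le t \le t_1$, be a regular orbit segment. Suppose the orbits of all nearby points of $W = 0$ are also regular on $[0,t_1]$, and let $M$ be the $2 \times 2$ derivative at $Z(0)$ of the resulting time-$t_1$ map of the plane. Let $\ee \to 0$, $Z_\ee \to Z(0)$, and $t_\ee \to t_1$. Then $\varphi^\ee_t(Z_\ee) \to Z(t)$ uniformly on bounded intervals of $t \ge 0$, the value of $H_\ee$ at $\varphi^\ee_{t_\ee}(Z_\ee)$ tends to $Y(t_1)$, and
\[
\rD \varphi^\ee_{t_\ee}(Z_\ee) \to \begin{bmatrix} M & 0 \\ 0 & 0 \end{bmatrix}.
\]
\label{le:smooth}
\end{lemma}

\section{Proof of Theorem \ref{th:main}}
\label{sec:proof}

There are seven steps. Step 1 fixes the parameters of the relay system. Steps 2--6 show that, for small $\ee$, every vector field near $f_\ee$ has a Lorenz attractor. Step 7 returns to \eqref{eq:LV}. We use the coordinates $(u,s,W)$.

\step{1}{Unfold the butterfly.}
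For small $\sigma > 0$ let $\nu = \frac{1 - \sigma}{1 + \sigma}$, and define $\rho$ and $t_0$ by
\begin{equation}
A \rho^{\nu - 1} = \tfrac{3}{2}, \qquad \re^{-(1 + \sigma) t_0} = 1.2 \rho.
\label{eq:rho}
\end{equation}
Since $A < \frac{3}{2}$ we have $\rho \to 0$ as $\sigma \to 0$. By Proposition \ref{pr:butterfly}(iii) we can adjust $(\kappa_+,\kappa_-,k)$, by amounts that tend to zero with $\sigma$, so that $g_\pm(0) = \pm \rho b$. Introduce the scaled coordinates
\[
\xi = \frac{u}{\rho b}, \qquad S = \frac{A s}{\rho b}.
\]
As $\sigma \to 0$ we have $g_\pm'(s) \to \mp A$ uniformly for $-0.1 \le S \le 2$. Also $A \re^{2 \sigma t_0} = A (1.2 \rho)^{\nu - 1} \to \frac{3}{2}$. We can therefore fix $\sigma < \frac{1}{4}$ such that $t_0 \ge 2$ and, for all $-0.1 \le S \le 2$ and $|\xi| \le 1.2$,
\begin{gather}
\left| \frac{g_\pm(s)}{\rho b} \mp (1 - S) \right| \le 0.004, \qquad
\tfrac{3}{2} \big| |\xi|^\nu - |\xi| \big| \le 0.004, \label{eq:g0} \\
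\mp \nu g_\pm'(s) \, \re^{2 \sigma t_0} \ge 1.48. \label{eq:g1}
\end{gather}
From now on $O(\cdot)$ and $o(1)$ refer to $\ee \to 0$. Constants are independent of $\ee$ unless they have $\ee$ as a subscript.

\step{2}{Passage near the saddle.}
Choose $c > 0$ with $H_\ee(c \ee) > \frac{3}{4}$ and $H_\ee(-c \ee) < -\frac{3}{4}$. These conditions do not depend on $\ee$. Define a box, an entry section, and two exit sections by
\begin{gather*}
B = \{ |u| \le b,\, |s| \le b,\, |W| \le c \ee \}, \\
\Sigma = B \cap \{ s = b,\, |\xi| \le 1.2 \}, \qquad
\Pi_\pm = B \cap \{ u = \pm b,\, -0.1 \le S \le 2 \}.
\end{gather*}
Let $K$ be a closed ball whose interior contains $B$ and the relay orbits that define $g_\pm$. Let $f$ be any $C^3$ vector field with $\| f - f_\ee \|_{C^1(K)} < \eta(\ee)$, where $0 < \eta(\ee) \le \ee$ will be reduced twice below. In $B$ we have
\begin{equation}
\dot{u} = (1 + \sigma) u + O(\ee), \qquad \dot{s} = -(1 - \sigma) s + O(\ee), \qquad \dot{W} = u - s - H_\ee(W) + O(\ee),
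\label{eq:box}
\end{equation}
and, for some $c_0 > 0$,
\begin{equation}
\rD f = \begin{bmatrix}
1 + \sigma + O(\ee) & O(\ee) & O(1) \\
O(\ee) & -1 + \sigma + O(\ee) & O(1) \\
O(1) & O(1) & -m
\end{bmatrix}, \qquad m \ge \frac{c_0}{\ee}.
\label{eq:jac}
\end{equation}
So $f$ points strictly outwards on the faces $u = \pm b$ and strictly inwards on the other four faces. The field $f_\ee$ has an equilibrium inside $B$, given by $y = q = H_\ee(W) = 0$. It is non-degenerate by \eqref{eq:jac}, so for small $\eta(\ee)$ it continues to an equilibrium $Z^*$ of $f$.

Let $\hat{Z} = (\hat{u},\hat{s},\hat{W})$ be the difference of two solutions in $B$, and let $L = \hat{u}^2 - \hat{s}^2 - \hat{W}^2$. Since $B$ is convex, \eqref{eq:jac} gives
\begin{equation}
\dot{L} \ge \| \hat{Z} \|^2
\label{eq:L}
\end{equation}
for small $\ee$. The same inequality holds for the linearisation at $Z^*$, so $Z^*$ is hyperbolic with a one-dimensional unstable manifold. By integrating \eqref{eq:L} we see that an orbit which stays in $B$ for all positive time, or for all negative time, converges to $Z^*$ in that direction. Two distinct solutions that stay in $B$ for $t \ge 0$ have $L < 0$. Two that stay in $B$ for $t \le 0$ have $L > 0$.

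Let $\ell$ be the set of points of $\Sigma$ whose forward orbits stay in $B$. Let $\Sigma_\pm$ be the relatively open sets of points of $\Sigma$ that leave through $u = \pm b$. By \eqref{eq:box} the sides $\xi = \pm 1.2$ lie in $\Sigma_\pm$, so every line of constant $W$ in $\Sigma$ meets $\ell$. Since $L < 0$ for pairs of points of $\ell$, this set is the graph $u = \psi(W)$ of a $1$-Lipschitz function on $[-c \ee, c \ee]$. We call any such graph in $\Sigma$ a {\em vertical curve}. The sets $\Sigma_+$ and $\Sigma_-$ lie to the right and left of $\ell$, and $u = O(\ee)$ on $\ell$.

By \eqref{eq:box} the exit time $t$ of a point of $\Sigma_\pm$ satisfies $\re^{-(1 + \sigma) t} = \rho |\xi| + O(\ee)$. Its exit point has $s = b \re^{-(1 - \sigma) t} + O(\ee)$. Using \eqref{eq:rho} we obtain, uniformly,
\begin{equation}
t \ge t_0 - o(1), \qquad S = \tfrac{3}{2} |\xi|^\nu + o(1).
\label{eq:exit}
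\end{equation}
In particular the exit point lies in $\Pi_\pm$.

As the initial point approaches $\ell$ or $Z^*$, the exit time tends to infinity. Any limit of exit points then has its backward orbit in $B$. Each face $u = \pm b$ contains only one such point, because two would have $L \le 0$. These two points are where the branches of the unstable manifold of $Z^*$ leave $B$, and they are interior to $\Pi_\pm$.

\step{3}{Construct a trapping region.}
We apply Lemma \ref{le:smooth} to the orbits that define $g_\pm$. By compactness its conclusions hold uniformly over $\Pi_\pm$. They concern a bounded time interval, so after reducing $\eta(\ee)$ they hold with $f$ in place of $f_\ee$.

Hence the orbit of each point of $\Pi_\pm$ first returns to $B$ within a bounded time $t_{\max}$. It arrives on the face $s = b$ with $u = g_\pm(s) + o(1)$, where $s$ is the initial value. At arrival $|W| < c \ee$, because $H_\ee(W) = Y + o(1)$ and $|Y| < \frac{1}{2}$. By \eqref{eq:g0} the arrival point has $|\xi| \le 1.11$, so it is interior to $\Sigma$. We call these orbit segments {\em outer arcs}.

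We thus have a first return map $R : \Sigma \setminus \ell \to \Sigma$. By \eqref{eq:g0} and \eqref{eq:exit},
\begin{equation}
\left| \xi \circ R \mp \big( 1 - \tfrac{3}{2} |\xi| \big) \right| \le 0.01 \qquad \text{on } \Sigma_\pm.
\label{eq:R0}
\end{equation}
By Step 2 the restriction of $R$ to $\Sigma_\pm$ has a continuous extension $R_\pm$ to $\Sigma_\pm \cup \ell$. It sends $\ell$ to a single point $p_\pm$ on the unstable manifold of $Z^*$.

Let $\Omega$ consist of the outer arcs together with all points of $B$ whose forward orbits either stay in $B$ or first leave it through $\Pi_+ \cup \Pi_-$. This set is compact and forward invariant, and it contains a neighbourhood of $Z^*$. Every orbit in $\Omega$ converges to $Z^*$ or crosses the interior of $\Sigma$. Either way it enters ${\rm int}(\Omega)$ and stays there. By compactness $\varphi_t(\Omega) \subset {\rm int}(\Omega)$ for large $t$. So
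\[
\Lambda = \bigcap_{t \ge 0} \varphi_t(\Omega)
\]
is an attracting set whose only equilibrium is $Z^*$.

\step{4}{An invariant expanding cone.}
Let $\zeta = (\zeta_1,\zeta_2,\zeta_3)$ be the cross product of two solutions of the variational equation. It satisfies $\dot{\zeta} = {\rm trace}(\rD f) \zeta - \rD f^{\sf T} \zeta$. Write $\zeta_\perp = (\zeta_1,\zeta_2)$. In $B$, \eqref{eq:jac} gives
\[
\dot{\zeta}_3 = (2 \sigma + O(\ee)) \zeta_3 + O(\| \zeta_\perp \|), \qquad
\dot{\zeta}_\perp = -m \zeta_\perp + O(\| \zeta \|).
\]
So $\chi = \| \zeta_\perp \|/|\zeta_3|$ satisfies $\dot{\chi} \le -c_0 \chi/\ee + C (1 + \chi)^2$. Fix any $\chi_0 > 0$. For small $\ee$ the cone $\chi \le \chi_0$ is invariant while the orbit remains in $B$, and within it $\chi(t) \le \chi_0 \re^{-c_0 t/\ee} + O(\ee)$. Consequently
\begin{equation}
\zeta_3(t) = \zeta_3(0) \exp \big( 2 \sigma t + O(\ee (1 + t)) \big).
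\label{eq:zetaIn}
\end{equation}

Along an outer arc $\zeta$ is multiplied by the cofactor matrix of $\rD \varphi_t$. By Lemma \ref{le:smooth} this matrix is ${\rm diag}(0,0,\det M) + o(1)$. The matrix $M$ maps the field \eqref{eq:slide} at $(\pm b,s)$ to the field at $(g_\pm(s),b)$. It maps $(0,1)$ to $(g_\pm'(s),0)$ plus a multiple of the field. Hence $\det M = \pm \nu g_\pm'(s)$, which is negative.

Now consider a full circuit from $\Sigma$ to $\Sigma$ that spends time $t$ in $B$. It maps the cone $\chi \le \chi_0$ into a cone $\chi \le o(1)$. By \eqref{eq:g1}, \eqref{eq:exit}, and \eqref{eq:zetaIn}, it multiplies $\zeta_3$ by a negative factor of modulus at least
\begin{equation}
1.46 \, \re^{\sigma (t - t_0)}.
\label{eq:circuit}
\end{equation}

Call a vector $v = (v_u,0,v_W)$ tangent to $\Sigma$ {\em horizontal} if $|v_W| \le |v_u|$. We have
\[
v \times f = \big( -v_W \dot{s},\; v_W \dot{u} - v_u \dot{W},\; v_u \dot{s} \big),
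\]
and on $\Sigma$ the field is bounded with $\dot{s} = -(1 - \sigma) b + O(\ee)$. So we can choose $\chi_0$ such that $v \times f$ lies in the cone whenever $v$ is horizontal. A circuit carries $v \times f$ to $v' \times f$, where $v' = \rD R \, v$. Therefore, for horizontal $v \ne 0$ and small $\ee$,
\begin{equation}
v_u'/v_u \le -1.45, \qquad |v_W'| \le \tfrac{1}{2} |v_u'|.
\label{eq:R1}
\end{equation}

\step{5}{Singular hyperbolicity.}
The only unbounded term of $\rD f_\ee$ is $-H_\ee'(W)$, which is negative and on the diagonal. So the symmetric part of $\rD f$ is bounded above on $K$, and $\varsigma_1 \le \re^{C t}$ on $\Omega$.

The divergence of $f$ is bounded above on $K$ and is at most $-c_0/(2 \ee)$ in $B$. Each circuit spends time at least $1$ in $B$ and at most $t_{\max}$ outside it. Hence on $\Omega$, for some $c_1 > 0$,
\begin{equation}
\varsigma_1 \varsigma_2 \varsigma_3 \le C_\ee \re^{-c_1 t/\ee}.
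\label{eq:vol}
\end{equation}
For the same reason the volume factor of one circuit is $o(1)$. Since $\dot{s}$ is nearly constant on $\Sigma$, this gives
\begin{equation}
|\det \rD R| \le \tfrac{1}{4}.
\label{eq:detR}
\end{equation}

Every point of $\Omega$ reaches $B$ within time $t_{\max}$. Take $\zeta = (0,0,1)$ at that moment. By Step 4 it lies in the cone whenever the orbit is subsequently in $B$. A circuit lasts at most $t + t_{\max}$, so \eqref{eq:zetaIn} and \eqref{eq:circuit} show that $\| \zeta \|$ grows at a uniform exponential rate. Thus on $\Omega$, for some $c_2 > 0$,
\begin{equation}
\varsigma_1 \varsigma_2 \ge C_\ee^{-1} \re^{c_2 t}.
\label{eq:area}
\end{equation}
It follows that
\[
\frac{\varsigma_3}{\varsigma_2} = \frac{\varsigma_1 \cdot \varsigma_1 \varsigma_2 \varsigma_3}{(\varsigma_1 \varsigma_2)^2} \le C_\ee^3 \, \re^{(C - c_1/\ee) t},
\]
which decays exponentially when $\ee$ is small. Theorem \ref{th:BG} supplies a splitting over $\Lambda$ that satisfies \eqref{eq:dom}. The angle between its two bundles is bounded away from zero. So $\| \rD \varphi_t|_{E^s} \|$ and $|\det(\rD \varphi_t|_{E^{cu}})|$ agree with $\varsigma_3$ and $\varsigma_1 \varsigma_2$ up to bounded factors. Then \eqref{eq:vol} and \eqref{eq:area} give \eqref{eq:sh}.

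\step{6}{Find a dense orbit.}
Call a graph $W = w(u)$ in $\Sigma$, over an interval of positive length, a {\em horizontal curve} if $w$ is $\frac{1}{2}$-Lipschitz. Its {\em width} is the length of the interval. It meets any vertical curve at most once. By \eqref{eq:R1}, $R$ maps a horizontal curve that avoids $\ell$ to a horizontal curve at least $1.45$ times as wide. Below, $R^j$ is applied only to points at which it is defined. Let
\[
\Lambda_\Sigma = \bigcap_{j \ge 0} {\rm cl} \big( R^j(\Sigma) \big).
\]
Return times exceed $1$, so $\Lambda_\Sigma \subset \Lambda$. We make three claims about an arbitrary horizontal curve $\Gamma$. The first is the argument of Williams \cite{Wi79}.

{\em (a) Some iterate of $\Gamma$ contains a horizontal curve with one end on $\ell$ and the other at $p_+$ or $p_-$.}
If the current curve avoids $\ell$, apply $R$. Otherwise apply $R$ to the wider of its two pieces, which gives a curve with an end at $p_+$ or $p_-$. If this curve meets $\ell$ we are finished. If not, apply $R$ again, so that the width has grown by a factor of at least $1.45^2/2 > 1$. Widths are bounded, so the process stops.

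{\em (b) Any vertical curve $\mathcal{V}$ through a point of $R(\Sigma)$ meets some iterate of $\Gamma$.}
Suppose $\mathcal{V}$ contains $R(p)$ with $p \in \Sigma_+$. By \eqref{eq:R1} the segment of constant $W$ from $\ell$ to $p$ maps to a horizontal curve that runs leftwards from $p_+$ to $R(p)$. So $p_+$ is strictly to the right of $\mathcal{V}$. By \eqref{eq:R0} we have $\xi(R(p)) \ge -0.81$ and $\xi(p_-) < -0.98$, while $\xi$ varies by less than $0.01$ along $\mathcal{V}$. So $p_-$ is strictly to the left of $\mathcal{V}$. The case $p \in \Sigma_-$ gives the same two conclusions.

Suppose the curve in (a) ends at $p_+$; the other case is symmetric. Its image joins $p_+$ to $R(p_+)$, and $-0.53 < \xi(R(p_+)) < -0.47$. The part of this image to the left of $\ell$ maps to a curve joining $p_-$ to $R^2(p_+)$, and $\xi(R^2(p_+)) > -0.31$. If $\xi > -0.4$ throughout $\mathcal{V}$, the first of these curves meets $\mathcal{V}$. Otherwise $\xi < -0.39$ throughout $\mathcal{V}$ and the second does.

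{\em (c) The closure of $\bigcup_{j \ge 0} R^j(\Gamma)$ contains $\Lambda_\Sigma$.}
Let $j \ge 1$, and let $p \in R(\Sigma)$ be a point at which $R^j$ is defined. Let $\mathcal{C}$ be the relatively open set of points of $\Sigma$ that visit $\Sigma_+$ and $\Sigma_-$ in the same order as $p$ at times $0,\ldots,j-1$. Using $R_\pm$ we extend $u \circ R^j$ continuously to ${\rm cl}(\mathcal{C})$. At a point of ${\rm cl}(\mathcal{C}) \setminus \mathcal{C}$ some iterate lies on $\ell$ and the next is $p_+$ or $p_-$. So the extension takes only finitely many values on this set. By \eqref{eq:R1}, after moving $p$ arbitrarily little within $R(\Sigma)$, the number $u(R^j(p))$ is not one of them.

Let $\mathcal{V}$ be the component through $p$ of the level set of $u \circ R^j$ in $\mathcal{C}$. If $v \ne 0$ is tangent to $\mathcal{V}$, then $\rD R^j v$ is not horizontal. By \eqref{eq:R1} none of $v, \rD R \, v, \ldots, \rD R^j v$ is horizontal. Thus $\mathcal{V}$ is a $1$-Lipschitz graph over $W$. It cannot reach the sides $\xi = \pm 1.2$, and by our choice of $p$ it cannot approach ${\rm cl}(\mathcal{C}) \setminus \mathcal{C}$. So it is a vertical curve.

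Suppose neither $v$ nor $v' = \rD R \, v$ is horizontal, and let $e'$ be the image under $\rD R$ of the unit vector in the $u$-direction. By \eqref{eq:R1},
\[
|\det \rD R| \, |v_W| = |e_u' v_W' - e_W' v_u'| \ge \tfrac{1}{2} |e_u'| \, |v_W'|.
\]
Then \eqref{eq:detR} gives $|v_W'| \le \frac{1}{2} |v_W|$. Hence $R^j(\mathcal{V})$ has length at most $C 2^{-j}$. It contains $R^j(p)$, and by (b) it meets an iterate of $\Gamma$. So every point of ${\rm cl}(R^{j+1}(\Sigma))$ is within distance $C 2^{-j}$ of the union of the iterates of $\Gamma$. This proves (c).

By (a), each of the nested sets ${\rm cl}(R^j(\Sigma))$ contains a horizontal curve from $\ell$ to $p_+$ or $p_-$. By the Arzel\`a--Ascoli theorem $\Lambda_\Sigma$ contains such a curve $\Gamma_0$. The curves constructed in (b) show that both $p_+$ and $p_-$ belong to $\Lambda_\Sigma$.

Take an open set $U$ that meets $\Lambda_\Sigma$, and an integer $j_0$. The points $p \in \Gamma_0$ with $R^j(p) \in U$ for some $j \ge j_0$ form an open subset of $\Gamma_0$. This subset is dense, by (c) applied to a piece of the $j_0$-th iterate of any subarc. By Baire's theorem there exists $p \in \Gamma_0$ whose $R$-orbit accumulates on all of $\Lambda_\Sigma$.

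The $\omega$-limit set of $p$ under the flow is a closed invariant subset of $\Lambda$ that contains $\Lambda_\Sigma$. It contains $p_\pm$, so it contains $Z^*$ and the unstable manifold of $Z^*$. Any other orbit in $\Lambda$ lies on outer arcs at arbitrarily negative times, so it passes through $\bigcap_j R^j(\Sigma) \subset \Lambda_\Sigma$. Therefore $\omega(p) = \Lambda$, and $\Lambda$ is a Lorenz attractor.

\step{7}{Return to the competition equations.}
Fix $\ee$ so small that Steps 2--6 hold, and apply Lemma \ref{le:realise} with $\eta = \eta(\ee)$. For each system in the resulting open set, the flow on $\mathcal{M}$ has a Lorenz attractor $\Lambda$. By Lemma \ref{le:realise}(ii), $\Lambda$ is asymptotically stable in $\R^n$, so it is an attractor of \eqref{eq:LV}. This proves (i).

Every orbit in the basin enters $\pi^{-1}({\rm int}(\Omega))$, so it suffices to consider $x$ in this set. By \eqref{eq:area} the derivative of the flow on $\mathcal{M}$ at $\pi(x)$ has norm $\varsigma_1 \ge C_\ee^{-1/2} \re^{c_2 t/2}$. Now differentiate $\pi \circ \varphi_t = \varphi_t \circ \pi$. Since $\rD \pi(x)$ is onto and $\rD \pi$ is bounded along the orbit, we obtain \eqref{eq:lyap}.

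Finally extend $f$ from a neighbourhood of $\Omega$ to the three-sphere, and let $\mu$ be the measure given by Theorem \ref{th:APPV}. The points $x$ and $\pi(x)$ have the same time averages. Preimages of Lebesgue null sets under the submersion $\pi$, and under the flow, are null. This proves (iii).
\hfill $\Box$

\section{Discussion}
\label{sec:conc}

We have shown that Lotka--Volterra competition can sustain robust chaotic coexistence as soon as the dimension permits any chaos. In the open set of Theorem \ref{th:main} the attractor is not interrupted by periodic windows. Its return map is close to $\xi \mapsto {\rm sgn}(\xi) - \frac{3}{2} \xi$, so it is of the non-orientable Lorenz type. The equilibrium it contains is the unique coexistence equilibrium of \eqref{eq:LV}.

The coefficients were obtained by choosing $\lambda_+$, $\lambda_-$, $\sigma$, $\ee$, $\alpha$, and $\delta$ in turn. They involve widely separated time scales and we have not estimated the size of the open set. The theorem therefore says nothing about the particular coefficients simulated in \cite{ArCo82,Va06}. Nor does it assert that $\Lambda$ is the only attractor. It would be useful to continue the butterfly numerically and see whether Lorenz attractors extend to moderate parameter values.

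Our construction uses unequal growth rates. When the four growth rates are equal, the relative abundances obey a replicator equation with four strategies after a change of time. This in turn is equivalent to a three-species Lotka--Volterra system with no sign restrictions \cite{HoSi98}. We do not know whether robust chaotic attractors occur in this smaller family.

\appendix

\section{Calculations for the excursions}
\label{app:exc}

\begin{proof}[Proof of Lemma \ref{le:exc}]
Let $\omega = \pi/T$ and $\Delta = \lambda^2 + \omega^2$. By \eqref{eq:half} the derivative of $Q - W$ is $h$, and
\[
\ddot{W} - 2 \lambda \dot{W} + \Delta W = Q - W.
\]
Consider the solution that is at $(Y,Q,0)$ at time zero, where $\vartheta = h - Y > 0$, and let $w(t) = W(-t)$. Then $\ddot{w} + 2 \lambda \dot{w} + \Delta w = Q - h t$, with $w(0) = 0$ and $\dot{w}(0) = \vartheta$. Hence
\begin{equation}
w(t) = C_1 \re^{-\lambda t} \frac{\sin \omega t}{\omega} + C_2 \big( 1 - \re^{-\lambda t} \cos \omega t \big) - \frac{h t}{\Delta},
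\label{eq:w}
\end{equation}
where $C_2 = Q/\Delta + 2 \lambda h/\Delta^2$ and $C_1 = \vartheta - \lambda C_2 + h/\Delta$. If $t_*$ is the first positive zero of $w$, then $(Y,Q)$ is the end of an excursion that starts at
\begin{equation}
\big( h - \dot{w}(t_*),\; Q - h t_* \big).
\label{eq:start}
\end{equation}

Put $\theta = \omega/\lambda = \pi/(\ln(\kappa \lambda) - 1)$ and $\Phi_\lambda(z) = \lambda^2 w(T + z/\lambda)$. Since $\omega T = \pi$ and $\re^{-\lambda T} = \re/(\kappa \lambda)$,
\[
\Phi_\lambda(z) = -\frac{C_1}{\kappa} \re^{1-z} \frac{\sin \theta z}{\theta}
+ \lambda^2 C_2 \left( 1 + \frac{\re^{1-z} \cos \theta z}{\kappa \lambda} \right)
- \frac{h (T + z/\lambda)}{1 + \theta^2}.
\]
As $\lambda \to \infty$, both $\theta$ and $T$ tend to zero with all their $\kappa$-derivatives. Likewise $C_1 \to \vartheta$ and $\lambda^2 C_2 \to Q$. So $\Phi_\lambda$ converges to
\[
\Phi(z) = Q - \frac{\vartheta}{\kappa} \, z \re^{1-z},
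\]
with all derivatives in $(z,\vartheta,Q,h,\kappa)$, uniformly on compact sets.

Next we show that $w > 0$ on $(0,\, T - \bar{z}/\lambda]$ when $\bar{z}$ is a large constant and $\lambda$ is large. On $(0,1/\lambda]$ the first term of \eqref{eq:w} is at least $C_1 t/(2 \re)$ and the other two are $O(t/\lambda)$. On $[1/\lambda,\, T - \bar{z}/\lambda]$ the first term is positive and log-concave, so its minimum is at an end point. After multiplication by $\lambda^2$ its end values tend to $\infty$ and to $(\vartheta/\kappa) \bar{z} \re^{1 + \bar{z}}$. The sum of the other two terms, multiplied by $\lambda^2$, has modulus at most $2 |Q| + o(1)$. So any sufficiently large $\bar{z}$ will do, and it remains to find the first zero of $\Phi_\lambda$ with $z \ge -\bar{z}$.

The function $z \re^{1-z}$ increases from $-\infty$ to $1$ on $(-\infty,1]$. In case (i) we have $\kappa Q < \vartheta$, so the first zero of $\Phi$ is less than $1$ and $\Phi' < 0$ there. The first zero $z_*$ of $\Phi_\lambda$ converges to it in $C^1$ as a function of $(Y,Q,h,\kappa)$. Now $t_* = T + z_*/\lambda$ and $\dot{w}(t_*) = \Phi_\lambda'(z_*)/\lambda < 0$. Substituting these into \eqref{eq:start} proves (i).

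For (ii) we solve
\[
\Phi_\lambda(z) = 0, \qquad \Phi_\lambda'(z) = 0, \qquad Q - h (T + z/\lambda) = v,
\]
for $(z,\vartheta,Q)$. The limiting equations have the solution $(1,\kappa v,v)$. At this point $\partial \Phi/\partial \vartheta = -1/\kappa$, $\Phi'' = v$, and $\partial \Phi'/\partial \vartheta = 0$, so the solution is non-degenerate. Hence for large $\lambda$ there is a solution that converges to it in $C^1$ as a function of $(v,h,\kappa)$. The resulting double zero of $\Phi_\lambda$ is its first zero, because $\Phi > 0$ for $z < 1$ and $\Phi_\lambda'' > 0$ near $z = 1$. By \eqref{eq:start} the excursion starts at $(h,v)$. It ends at $(h - \vartheta,Q)$, which proves (ii).
\end{proof}

\section{Calculations for the smoothed system}
\label{app:smooth}

\begin{proof}[Proof of Lemma \ref{le:smooth}]
Write $Z_\ee(t) = (Y_\ee,Q_\ee,W_\ee) = \varphi^\ee_t(Z_\ee)$. The function $H_\ee$ is the derivative of the convex function $-k W + (1+k) \Theta_\ee(W)$, and $H_0$ is the subdifferential of the corresponding function with $\ee = 0$. We have $0 \le \Theta_\ee - \Theta_0 \le \ee \ln 2$. Adding the two subgradient inequalities therefore gives
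\[
\big( H_\ee(W_\ee) - h \big)(W_\ee - W) \ge -(1+k) \ee \ln 2, \qquad \text{for all } h \in H_0(W).
\]
The other terms of \eqref{eq:relay} are uniformly Lipschitz and lie within $O(\ee)$ of their limits. So $\frac{d}{dt} \| Z_\ee - Z \|^2 \le C \| Z_\ee - Z \|^2 + C \ee$, and Gr\"onwall's inequality gives uniform convergence. With $\ee = 0$ the same estimate shows that forward orbits of the relay system are unique.

Let $t_*$ be a time interior to a sliding segment, let $Y_* = Y(t_*)$, and let $\gamma > 0$ be small. On a fixed interval around $t_*$, for small $\ee$, we have $|y - Y_*| \le \gamma$ along $Z_\ee$. There $\dot{W}_\ee \le -\gamma$ whenever $H_\ee(W_\ee) \ge Y_* + 2 \gamma$, and $\dot{W}_\ee \ge \gamma$ whenever $H_\ee(W_\ee) \le Y_* - 2 \gamma$. Since $W_\ee = o(1)$, after a time $o(1)$ the value $H_\ee(W_\ee)$ enters $[Y_* - 2 \gamma, Y_* + 2 \gamma]$ and remains there. Hence $H_\ee(W_\ee) \to Y$ locally uniformly in the interiors of sliding segments. This includes a neighbourhood of $t_1$, because sliding continues past $t_1$.

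Put $m_\ee(t) = H_\ee'(W_\ee(t)) \ge 0$. Since $-k < Y < 1$ inside sliding segments, $W_\ee/\ee$ is bounded there, so $m_\ee \to \infty$ locally uniformly. Inside excursions $m_\ee \to 0$ locally uniformly. The variational equation is
\[
\dot{v} = J_\ee(t) v - m_\ee(t) \, (0,0,v_W),
\]
where $J_\ee$ is uniformly bounded. As $m_\ee \ge 0$, its solutions with a given initial value are uniformly bounded. Consequently, across any time interval of length $2 \gamma$, the pair $(v_Y,v_Q)$ changes by $O(\gamma)$ and
\begin{equation}
v_W(t + \gamma) = v_W(t - \gamma) \exp \left( -\int_{t - \gamma}^{t + \gamma} m_\ee \right) + O(\gamma).
\label{eq:jump}
\end{equation}

We now follow $v$ along the finitely many segments, letting $\ee \to 0$ and then $\gamma \to 0$. Inside a sliding segment $v_W \to 0$ by \eqref{eq:jump}, and in the limit $(v_Y,v_Q)$ obeys the linear sliding equation. Inside an excursion the coefficients converge to those of the corresponding affine system. Where sliding ends and an excursion begins, \eqref{eq:jump} shows that the limit of $v_W$ starts from zero.

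It remains to treat a time $t_*$ at which two excursions meet. Here $Y_* = Y(t_*) \notin [-k,1]$, so $\dot{W}_\ee = y - H_\ee$ is bounded away from zero near $t_*$. With $h = H_\ee(W_\ee)$ as the variable of integration, $m_\ee \,dt = dh/(y - h)$. So the integral in \eqref{eq:jump} tends to the finite number $\int_{-k}^1 |Y_* - h|^{-1} \,dh$.

Thus $\rD \varphi^\ee_{t_\ee}(Z_\ee)$ has a limit that depends only on the orbit $Z(t)$. Its third column and third row are zero because the first and last segments are sliding segments. The same convergence holds along every sequence of initial points tending to any nearby point of $W = 0$. It is therefore locally uniform on this plane, with a continuous limit. Since the maps themselves converge, the upper-left block of the limit is the derivative $M$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AfBy77}
V.S.~Afraimovich, V.V.~Bykov, and L.P.~Shilnikov.
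The origin and structure of the Lorenz attractor.
{\em Dokl. Akad. Nauk SSSR}, 234:336--339, 1977.

\bibitem{ArPa09}
V.~Ara\'ujo, M.J.~Pacifico, E.R.~Pujals, and M.~Viana.
Singular-hyperbolic attractors are chaotic.
{\em Trans. Amer. Math. Soc.}, 361:2431--2485, 2009.

\bibitem{ArCo82}
A.~Arneodo, P.~Coullet, J.~Peyraud, and C.~Tresser.
Strange attractors in Volterra equations for species in competition.
{\em J. Math. Biol.}, 14:153--157, 1982.

\bibitem{BaYo98}
S.~Banerjee, J.A.~Yorke, and C.~Grebogi.
Robust chaos.
{\em Phys. Rev. Lett.}, 80:3049--3052, 1998.

\bibitem{Be05}
L.~Becks, F.M.~Hilker, H.~Malchow, K.~J\"urgens, and H.~Arndt.
Experimental demonstration of chaos in a microbial food web.
{\em Nature}, 435:1226--1229, 2005.

\bibitem{BeBa19}
V.N.~Belykh, N.V.~Barabash, and I.V.~Belykh.
A Lorenz-type attractor in a piecewise-smooth system: rigorous results.
{\em Chaos}, 29:103108, 2019.

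\bibitem{Be08}
E.~Beninc\`a {\em et al.}
Chaos in a long-term experiment with a plankton community.
{\em Nature}, 451:822--825, 2008.

\bibitem{BoGo09}
J.~Bochi and N.~Gourmelon.
Some characterizations of domination.
{\em Math. Z.}, 263:221--231, 2009.

\bibitem{Fe79}
N.~Fenichel.
Geometric singular perturbation theory for ordinary differential equations.
{\em J. Differential Equations}, 31:53--98, 1979.

\bibitem{Fi88}
A.F.~Filippov.
{\em Differential Equations with Discontinuous Righthand Sides.}
Kluwer, 1988.

\bibitem{GuWi79}
J.~Guckenheimer and R.F.~Williams.
Structural stability of Lorenz attractors.
{\em Publ. Math. IH\'ES}, 50:59--72, 1979.

\bibitem{Hi88}
M.W.~Hirsch.
Systems of differential equations which are competitive or cooperative: III. Competing species.
{\em Nonlinearity}, 1:51--71, 1988.

\bibitem{HoSi98}
J.~Hofbauer and K.~Sigmund.
{\em Evolutionary Games and Population Dynamics.}
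Cambridge University Press, 1998.

\bibitem{HuWe99}
J.~Huisman and F.J.~Weissing.
Biodiversity of plankton by species oscillations and chaos.
{\em Nature}, 402:407--410, 1999.

\bibitem{Jo95}
C.K.R.T.~Jones.
Geometric singular perturbation theory.
In {\em Dynamical Systems}, Lecture Notes in Math. 1609, pages 44--118. Springer, 1995.

\bibitem{KoVa13}
V.~Kozlov and S.~Vakulenko.
On chaos in Lotka--Volterra systems: an analytical approach.
{\em Nonlinearity}, 26:2299--2314, 2013.

\bibitem{MoPa05}
C.A.~Morales, M.J.~Pacifico, and B.~San Mart\'in.
Expanding Lorenz attractors through resonant double homoclinic loops.
{\em SIAM J. Math. Anal.}, 36:1836--1861, 2005.

\bibitem{OvTu17}
I.I.~Ovsyannikov and D.V.~Turaev.
Analytic proof of the existence of the Lorenz attractor in the extended Lorenz model.
{\em Nonlinearity}, 30:115--137, 2017.

\bibitem{Ro00}
C.~Robinson.
Nonsymmetric Lorenz attractors from a homoclinic bifurcation.
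{\em SIAM J. Math. Anal.}, 32:119--141, 2000.

\bibitem{RoCh11}
L.~Roques and M.D.~Chekroun.
Probing chaos and biodiversity in a simple competition model.
{\em Ecol. Complex.}, 8:98--104, 2011.

\bibitem{Sh81}
L.P.~Shilnikov.
The bifurcation theory and quasi-hyperbolic attractors.
{\em Uspekhi Mat. Nauk}, 36:240--241, 1981.

\bibitem{SiGl21}
D.J.W.~Simpson and P.A.~Glendinning.
Inclusion of higher-order terms in the border-collision normal form: persistence of chaos and applications to power converters.
arXiv:2111.12222, 2021.

\bibitem{Sm76}
S.~Smale.
On the differential equations of species in competition.
{\em J. Math. Biol.}, 3:5--7, 1976.

\bibitem{SuTo24}
M.~Susits and J.~T\'oth.
Rigorously proven chaos in chemical kinetics.
arXiv:2402.18523, 2024.

\bibitem{Va06}
J.A.~Vano, J.C.~Wildenberg, M.B.~Anderson, J.K.~Noel, and J.C.~Sprott.
Chaos in low-dimensional Lotka--Volterra models of competition.
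{\em Nonlinearity}, 19:2391--2404, 2006.

\bibitem{WaXi10}
R.~Wang and D.~Xiao.
Bifurcations and chaotic dynamics in a 4-dimensional competitive Lotka--Volterra system.
{\em Nonlinear Dyn.}, 59:411--422, 2010.

\bibitem{Wi79}
R.F.~Williams.
The structure of Lorenz attractors.
{\em Publ. Math. IH\'ES}, 50:73--99, 1979.

\end{thebibliography}

\end{document}
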